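\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
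\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hcoker}{/\!\!/}

\title{GAGA for the moduli space of Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $g\geq 4$ every holomorphic vector bundle on the moduli space of Riemann surfaces of genus $g$ is algebraic, and that its holomorphic and algebraic cohomology agree in degrees at most $g-3$. Both bounds are optimal. The theorem also holds for all finite covers and for the moduli spaces of $r$-Spin Riemann surfaces, and so gives their holomorphic Picard groups. To prove it we determine the exact Andreotti--Grauert concavity of moduli space, and establish a comparison theorem for the cohomology of arbitrary concave quasi-projective manifolds.
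\end{abstract}
\maketitle

\section{Introduction}

Write $\gM_g=\cT_g\hcoker\Gamma_g$ for the moduli space of Riemann surfaces of genus $g$, the orbifold quotient of Teichm\"uller space by the mapping class group. By a \emph{finite cover} of $\gM_g$ we mean $\cT_g\hcoker\Gamma$ for a finite index subgroup $\Gamma<\Gamma_g$. Such a cover is both a complex orbifold and a smooth Deligne--Mumford stack over $\bC$. So is each component of the moduli space $\gM_g^{1/r}$ of $r$-Spin Riemann surfaces, which is a $\bZ/r$-gerbe over a finite cover. Each of these spaces therefore has two kinds of vector bundles, and two kinds of coherent cohomology, which we denote by $H^*_\hol$ and $H^*_\alg$.

None of these spaces is compact, so Serre's GAGA theorem does not apply to them. The difficulty is already present for line bundles. Randal-Williams \cite{RW} computed the algebraic and topological Picard groups of $\gM_g^{1/r}$ for $g\geq 9$, but his results describe the holomorphic Picard group only modulo the topologically trivial bundles. Our purpose is to compare the two theories for bundles of every rank, in the largest possible range of degrees.

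\subsection{The comparison theorem}

\begin{thm}\label{thm:Main}
Let $\gX$ be a finite cover of $\gM_g$, or a component of $\gM_g^{1/r}$.
\begin{enumerate}[(i)]
\item If $g\geq 4$, analytification is an equivalence from the category of algebraic vector bundles on $\gX$ to the category of holomorphic vector bundles on $\gX$.
\item If $g\geq 3$ and $V$ is an algebraic vector bundle on $\gX$, then
$$H^q_\alg(\gX;V)\lra H^q_\hol(\gX;V)$$
is an isomorphism of finite-dimensional spaces for $q\leq g-3$, and is injective for $q=g-2$.
\end{enumerate}
\end{thm}

Neither bound can be improved. The obstruction is the hyperelliptic locus $\mathbf H\subset\gM_g$, which is smooth and closed of codimension $g-2$, and has affine coarse space.

\begin{example}[Genus three]\label{ex:Three}
Let $g=3$ and let $f$ be a holomorphic function on the divisor $\mathbf H$ which is not algebraic. The kernel of the map $\cO^2\to\cO_{\mathbf H}$ given by $(u,v)\mapsto u-fv$ is a holomorphic vector bundle of rank two. If it were algebraic, then by (ii) its inclusion into $\cO^2$ would be algebraic, and hence so would $f$. Thus (i) fails for $\gM_3$.
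\end{example}

\begin{example}[Degree $g-2$]\label{ex:Sharp}
Choose a resolution $0\to V_{g-2}\to\cdots\to V_0\to\cO_{\mathbf H}\to 0$ by algebraic vector bundles. By the finiteness in (ii), the iterated connecting map $H^0_\hol(\mathbf H;\cO)\to H^{g-2}_\hol(\gM_g;V_{g-2})$ has finite-dimensional kernel. Its target therefore has uncountable dimension, whereas algebraic cohomology has countable dimension. Thus the map in (ii) need not be surjective for $q=g-2$.
\end{example}

\subsection{Picard groups}

The case of rank one, together with \cite[\S 1.6]{RW}, gives the following.

\begin{cor}\label{cor:Pic}
For $g\geq 4$ and $\gX$ as in Theorem \ref{thm:Main}, the map $\Pic_\alg(\gX)\to\Pic_\hol(\gX)$ is an isomorphism. If $g\geq 9$ and $\gX$ is a component of $\gM_g^{1/r}$, then $c_1:\Pic_\hol(\gX)\to H^2(\gX;\bZ)$ is an isomorphism and $H^1_\hol(\gX;\cO)=0$.
\end{cor}

The last assertion follows from the exponential sequence, as $H^1(\gX;\bZ)=0$ by \cite{RW}. The presentations in \cite{RW} are thus presentations of the holomorphic Picard groups. For example, for $g\geq 9$ each component of $\gM_g^{1/2}$ has $\Pic_\hol\cong\bZ\oplus\bZ/4$.

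\subsection{Concavity}

Part (ii) of Theorem \ref{thm:Main} is a consequence of two results which are of interest in themselves.

\begin{defn}
A complex manifold or orbifold $X$ is \emph{concave of order $m$} if there is a smooth function $\psi:X\to(c_0,\infty)$, with $c_0\geq-\infty$, such that $\{\psi\geq c\}$ is compact for all $c>c_0$, and the Levi form of $\psi$ has at least $m$ positive eigenvalues outside a compact set.
\end{defn}

In the terminology of Andreotti and Grauert \cite{AG}, $X$ is then strongly $(\dim X-m+1)$-concave. They proved that in this case $H^q_\hol(X;V)$ is finite-dimensional for $q\leq m-2$ and every holomorphic vector bundle $V$.

\begin{thm}\label{thm:Concave}
For $g\geq 3$, the orbifold $\gM_g$ is concave of order $g-1$.
\end{thm}

By Example \ref{ex:Sharp} it is not concave of order $g$.

\begin{thm}\label{thm:Comparison}
Let $X$ be a smooth quasi-projective variety which is concave of order $m\geq 2$, and $V$ be an algebraic vector bundle on $X$. Then $H^q_\alg(X;V)\to H^q_\hol(X;V)$ is an isomorphism for $q\leq m-2$ and is injective for $q=m-1$.
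\end{thm}

No relation is assumed between the function $\psi$ and the algebraic structure of $X$. We prove Theorem \ref{thm:Concave} in \S\ref{sec:Concave}, by assembling $\psi$ from $2g-1$ families of Hodge norms. We prove Theorem \ref{thm:Comparison} in \S\ref{sec:Comparison}. There the first failure of the comparison is shown to be measured by a holonomic $\cD$-module, and rescaling Stokes data produces infinitely many composition factors of this module unless it is zero.

Part (i) of Theorem \ref{thm:Main} needs a different argument, given in \S\ref{sec:Bundles}. We show that for $g\geq 4$ a general complete intersection threefold in $\gM_g$, of suitable degrees, can be compactified analytically by adding finitely many points.

\subsection{Relation to earlier work}

When the boundary of a variety in a projective compactification has codimension $c$, comparison theorems in degrees at most $c-2$ are classical \cite[Chapter VI]{Hartshorne}, and for $c\geq 3$ vector bundles extend across the boundary \cite{FG,Siu69}. This applies well to Shimura varieties, for which see also Lan's higher Koecher principle \cite{Lan}. But the Satake boundary of $\gM_g$ has codimension two in every genus $g\geq 3$. For $\gM_g$ these theorems give only the case $q=0$ of Theorem \ref{thm:Main} (ii), and they do not give part (i).

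Concavity has been used by Favale, Pirola and Torelli \cite{FPT} in their work on holomorphic 1-forms on moduli space. Mondello \cite{Mondello} studied the complementary problem of convexity, and bounded the Dolbeault cohomological dimension of $\gM_g$ from above by $2g-2$. The holomorphic Picard groups of the universal Picard stacks are treated by Ebert and Randal-Williams \cite{ERW}; we do not use their results.

Several of our tools are borrowed. The treatment of short sublattices in \S\ref{sec:Concave} follows the reduction theory of Stuhler and Grayson \cite{Grayson}. The idea of using a connection to reduce a question on coherent cohomology to one on de Rham cohomology goes back to Ogus \cite{Ogus}. The estimate in Appendix \ref{app} is a version of Siegel's lemma, and related estimates are due to Marinescu \cite{Marinescu}.

\section{A concave exhaustion of $\gM_g$}\label{sec:Concave}

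Throughout this section $g\geq 3$. We write $\cL f$ for the Levi form of a function $f$.

\subsection{Volumes of sublattices}

Let $\Lambda=H^1(\Sigma_g;\bZ)$, with its intersection form. A point of Siegel space $\mathfrak H_g$ is a complex structure $J$ on $\Lambda_\bR$ such that $\langle u,v\rangle=u\cdot Jv$ is an inner product. A tangent vector at $J$ is a self-adjoint endomorphism $\xi$ which anticommutes with $J$. The complex line through $\xi$ is spanned by $\xi$ and $J\xi$, and the geodesic in the direction $\xi$ is the family of inner products $\langle e^{t\xi}u,e^{t\xi}v\rangle$.

All sublattices will be primitive, and $P+Q$ will denote the saturation of the sum. For $P\subset\Lambda$ let $v_P$ generate the top exterior power of $P$, and put $N_P(J)=\|v_P\|^2$. We have
\begin{equation}\label{eq:Submodular}
N_{P\cap Q}\,N_{P+Q}\leq N_P\,N_Q\qquad\text{and}\qquad N_{P^\perp}=N_P,
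\end{equation}
where $P^\perp$ is taken for the intersection form. The inequality is in \cite[\S 1]{Grayson}, and the equality holds because $\Lambda$ is self-dual of covolume one. Locally on $\mathfrak H_g$, only finitely many of the $N_P$ take values below a given bound.

A \emph{splitting} $\sigma$ is an unordered decomposition $\Lambda=\Lambda_1\oplus\cdots\oplus\Lambda_s$ into $s\geq 2$ non-zero summands which are orthogonal for the intersection form. Put $N_\sigma=\sum_i(N_{\Lambda_i}-1)$. By Wirtinger's inequality $N_\sigma\geq 0$, with equality precisely when every $\Lambda_{i,\bR}$ is $J$-invariant. This is the condition that $\sigma$ decomposes the principally polarised abelian variety $J$ as a product. We regard all these functions as functions on $\cT_g$ too, by the period map.

\begin{lem}\label{lem:Products}
Let $C$ be a non-hyperelliptic curve of genus $g$, and $W\subset H^0(K_C)$ have dimension $w\geq 1$. Then $W\cdot H^0(K_C)\subset H^0(K_C^2)$ has dimension at least $g+2w-3$.
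\end{lem}
\begin{proof}
For $w=g$ this is Noether's theorem, so suppose $w<g$. Take a general $\omega\in H^0(K_C)$, with divisor $D$. Then $\omega\notin W$, so $W$ injects into $H^0(K_C|_D)$, and no point of $D$ is a base point of $W$. By the general position theorem, $D$ consists of $2g-2$ distinct points, any $g-1$ of which impose independent conditions on $H^0(K_C)$. Choose $p_1,\ldots,p_w\in D$ imposing independent conditions on $W$, and further points $q_1,\ldots,q_{g-2}\in D$.

For each $i$, multiply an element of $W$ which is non-zero at $p_i$ and zero at the other $p$'s by a form which is non-zero at $p_i$ and zero at all the $q$'s. For each $j$, multiply an element of $W$ which is non-zero at $q_j$ by a form which is non-zero at $q_j$ and zero at the other $q$'s. These $w+g-2$ products are linearly independent on $D$. The subspace $\omega W$ vanishes on $D$ and contributes $w$ further dimensions.
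\end{proof}

\begin{lem}\label{lem:Rank}
Let $N$ be $N_P$ for an isotropic sublattice $P$ of rank $w\geq 1$, or $N_\sigma$ for a splitting with $w$ summands. Then $N$ is plurisubharmonic on $\cT_g$, and $\cL N$ has rank at least $g+2w-3$ at every non-hyperelliptic point.
\end{lem}
\begin{proof}
For any $P$, the second derivative of $N_P$ along the geodesic in the direction $\xi$ is $4\|\xi v_P\|^2$, where $\xi$ acts as a derivation. As $\mathfrak H_g$ is K\"ahler, $\cL N_P(\xi)$ is a positive multiple of $\|\xi v_P\|^2+\|(J\xi)v_P\|^2$. So $N_P$ is plurisubharmonic. If $\cL N_P(\xi)=0$ then both $\xi$ and $J\xi$ preserve $P_\bR$, and so
$$\xi P_\bR\subset P_\bR\cap JP_\bR.$$

If $P$ is isotropic this intersection is zero. Hence every null vector of $\cL N_P$ kills $W=P_\bR\oplus JP_\bR$, which has complex dimension $w$.

Now let $\sigma$ be a splitting and $J$ be a Jacobian. As Jacobians are indecomposable, each $U_i=\Lambda_{i,\bR}\cap J\Lambda_{i,\bR}$ is a proper subspace of $\Lambda_{i,\bR}$. So $U=\bigoplus U_i$ is a complex subspace of codimension at least $w$. A null vector of $\cL N_\sigma$ has image in $U$, and is self-adjoint, so it kills the orthogonal complement $W$ of $U$.

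Identify $(\Lambda_\bR,J)$ with $H^0(K_C)$. The differential of the period map is dual to multiplication of 1-forms. So in both cases the null space of $\cL N$ in $H^1(T_C)$ annihilates $W\cdot H^0(K_C)$, and Lemma \ref{lem:Products} applies.
\end{proof}

\subsection{Assembling the volumes}

Put $c_j=j(2g-j)$. Define continuous functions on $A_g=\mathfrak H_g/\mathrm{Sp}(\Lambda)$ by
$$a_j=\max_{\operatorname{rk}P=j}\frac{-\log N_P}{c_j}\quad(1\leq j\leq g),\qquad n_s=\min_{\sigma\text{ with $s$ summands}}N_\sigma\quad(2\leq s\leq g).$$
By Mahler's criterion the sets $\{a_1\leq t\}$ are compact. The zero set $Z_s$ of $n_s$ is the locus of products of at least $s$ factors. Given smooth bijections $F_s:(0,\infty)\to\bR$ with $F_s'<0$, we obtain $2g-1$ functions
$$(u_1,\ldots,u_{2g-1})=(a_1,\ldots,a_g,F_2(n_2),\ldots,F_g(n_g))$$
on $A_g\setminus Z_2$.

\begin{lem}\label{lem:Unique}
The $F_s$ can be chosen with the following property. At a point where $t=\max_i u_i>g^2$, the extremum defining any $u_i\geq t-1$ is attained by a unique sublattice or splitting. If it is a sublattice then it is isotropic.
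\end{lem}
\begin{proof}
By (\ref{eq:Submodular}) we have $\log N_P\geq-tc_j$ for all $P$ of any rank $0\leq j\leq 2g$. Call $P$ \emph{short} if $\log N_P\leq-(t-1)c_j$. Suppose that $P$ and $Q$ are short, of ranks $j$ and $j'$, and that neither contains the other. Let $k$ and $k'$ be the ranks of $P\cap Q$ and $P+Q$. Then
$$c_j+c_{j'}-c_k-c_{k'}=2(j-k)(j'-k)\geq 2,$$
while (\ref{eq:Submodular}) gives $t(c_k+c_{k'})\geq(t-1)(c_j+c_{j'})$. Hence $2t\leq c_j+c_{j'}\leq 2g^2$, a contradiction. So short sublattices are nested, and there is at most one of each rank. If $P$ is short of rank at most $g$ then $P^\perp$ is short too, so $P\subset P^\perp$.

We choose the $F_s$ by downward induction. Let $O_s\subset A_g$ be the open set where the minimum defining $n_s$ is uniquely attained. The decomposition of a principally polarised abelian variety into indecomposable factors is unique, so $O_s$ contains $Z_s\setminus Z_{s+1}$, where $Z_{g+1}=\emptyset$. Thus the compact set
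$$\{a_1\leq t,\ n_{s+1}\geq F_{s+1}^{-1}(t)\}\setminus O_s$$
is disjoint from $Z_s$. (The second condition is omitted if $s=g$.) These sets increase with $t$, so $n_s\geq\epsilon(t)$ on them for a positive non-increasing function $\epsilon$. It suffices to let $F_s$ tend to infinity at $0$ so slowly that $F_s(\epsilon(t))<t-1$ for all $t\geq g^2$.
\end{proof}

Let $M:\bR^{2g-1}\to\bR$ be a regularised maximum \cite[Lemma I.5.18]{Demailly}. It is smooth and non-decreasing in each variable, satisfies $\max\leq M\leq\max+\frac14$ and $M(u+(c,\ldots,c))=M(u)+c$, and is locally independent of $u_i$ where $u_i<\max-\frac12$. Put
$$\phi=M(u_1,\ldots,u_{2g-1}):\gM_g\lra\bR.$$
The period map $\gM_g\to A_g\setminus Z_2$ is proper, so the sublevel sets of $\phi$ are compact. By Lemma \ref{lem:Unique}, $\phi$ is smooth on $\{\phi>g^2+1\}$.

\begin{prop}\label{prop:Levi}
There is a continuous function $C\geq 0$ on $\{\phi>g^2+1\}$ such that at each point of this set the form $\cL\phi-C|\partial\phi|^2$ is negative semi-definite on some subspace of dimension $g-1$. At non-hyperelliptic points it is negative definite on some such subspace.
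\end{prop}
\begin{proof}
Write $M_i$ and $M_{ij}$ for the partial derivatives of $M$ at the given point, and let $A=\{i\mid M_i>0\}$. Since $M_i\geq 0$ everywhere, $M_{ij}=0$ unless $i,j\in A$. We also have $\sum_iM_i=1$ and $\sum_jM_{ij}=0$. For $i\in A$, Lemma \ref{lem:Unique} shows that locally $u_i=G_i(N_i)$, where $G_i'<0$ and $N_i$ is as in Lemma \ref{lem:Rank}.

Let $E$ be the subspace on which the $\partial u_i$ with $i\in A$ all agree. It has codimension at most $|A|-1\leq 2g-2$, so has dimension at least $g-1$. On $E$ we have $\partial u_i=\partial\phi$, and the term $\sum M_{ij}\,\partial u_i\,\overline{\partial u_j}$ of $\cL\phi$ vanishes. Thus on $E$
$$\cL\phi=-Q+\Big(\sum_{i\in A}M_i\frac{G_i''}{(G_i')^2}\Big)|\partial\phi|^2,\qquad\text{where }Q=\sum_{i\in A}M_i\,|G_i'|\,\cL N_i\geq 0.$$
The coefficient in brackets is continuous, which gives the first claim.

Suppose that $A$ involves $\alpha$ sublattices and $\beta$ splittings. The sublattices have distinct ranks, and the splittings have distinct numbers of summands, all at least two. So Lemma \ref{lem:Rank} applies to one of the $N_i$ with $w\geq\max(\alpha,\beta+1)$, and then $2w\geq|A|+1$. At a non-hyperelliptic point $Q$ therefore has rank at least $g+|A|-2$, and its restriction to $E$ has rank at least $g-1$.
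\end{proof}

\subsection{The hyperelliptic locus}

Say that a function $f$ is \emph{good} at a point if, for some constant $C$, the form $\cL f-C|\partial f|^2$ has at least $g-1$ negative eigenvalues there. This is an open condition on the 2-jet of $f$. If $f(x)=0$ and $e$ is a positive function, then $\cL(ef)=e\cL f+2\operatorname{Re}(\partial e\,\overline{\partial f})$ at $x$. By the Cauchy--Schwarz inequality, $ef$ is then good at $x$ if and only if $f$ is.

\begin{proof}[Proof of Theorem \ref{thm:Concave}]
In the moduli space of curves with level 3 structure, the hyperelliptic locus is a closed Stein submanifold, so it has a Stein neighbourhood \cite{Siu76}. Averaging and cutting off, we find a smooth function $h$ on $\gM_g$ which is strictly plurisubharmonic near $\mathbf H$.

We claim that on any compact set $K\subset\{\phi>g^2+1\}$ the function $\phi-\eta h$ is good for all small constants $\eta>0$. Near $K\cap\mathbf H$, on the subspace of Proposition \ref{prop:Levi} we have
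$$\cL(\phi-\eta h)-2C|\partial(\phi-\eta h)|^2\leq 2C\eta^2|\partial h|^2-\eta\cL h,$$
which is negative definite for small $\eta$. On the rest of $K$ the function $\phi$ is good, and the claim follows by openness and compactness.

For large $t$ let $K_t=\{|\phi-t|\leq 1\}$. Choose a smooth function $\eta(t)>0$ so small that on $K_t$ the function $\phi-\eta(t)h$ is good, $|\eta(t)h|<1$, and $|\eta'(t)h|<1$. Outside a compact set, the equation
$$\tilde\phi+\eta(\tilde\phi)h=\phi$$
then has a unique solution with $|\tilde\phi-\phi|<1$, and it is smooth. Near a point where $\tilde\phi=t$ we have $\phi-\eta(t)h-t=e\cdot(\tilde\phi-t)$, where $e$ takes the value $1+\eta'(t)h>0$ at that point. Hence $\tilde\phi$ is good everywhere outside a compact set.

As $\tilde\phi$ is proper, the constant in the definition of goodness may be taken to be $C(\tilde\phi)$ for a smooth function $C$. Choose $\chi$ with $\chi'>0$ and $\chi''=-C\chi'$. Then $\psi=-\chi(\tilde\phi)$ has
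$$\cL\psi=-\chi'\cdot\big(\cL\tilde\phi-C|\partial\tilde\phi|^2\big),$$
which has at least $g-1$ positive eigenvalues. After modifying it on a compact set so that it is defined everywhere, $\psi$ is the required function, with $c_0=-\sup\chi$.
\end{proof}

\section{The cohomology of concave varieties}\label{sec:Comparison}

In this section we prove Theorem \ref{thm:Comparison}. Let $X$ have dimension $n$, and fix an ample line bundle $L$. Concavity is used only through the estimate
\begin{equation}\label{eq:Growth}
\dim H^q_\hol(X;L^k)=O(k^n)\qquad\text{for }q\leq m-2,
\end{equation}
which is proved in Appendix \ref{app}. We refer to \cite{HTT} for the general theory of algebraic $\cD$-modules.

\subsection{A quasi-coherent Dolbeault complex}

The affine open sets $X_x=\{x\neq 0\}$, for algebraic sections $x$ of positive powers of $L$, form a basis for the Zariski topology. Let $\cA^q$ be the quasi-coherent sheaf on $X$ associated to the graded module of smooth $(0,q)$-forms on $X^\an$ with values in $\bigoplus_kL^k$. For an algebraic vector bundle $V$, a section of $\cA^q\otimes V$ over $X_x$ is thus a smooth $V$-valued $(0,q)$-form $\beta$ on $X_x^\an$ such that $x^k\beta$ extends smoothly to $X^\an$ for some $k$.

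Algebraic vector fields act on such forms by differentiation, and commute with $\bar\partial$. So $(\cA^\bullet,\bar\partial)$ is a complex of $\cD_X$-modules. If $\rho:X^\an\to X$ is the natural map, there are $\cD_X$-linear maps
$$\cO_X\lra\cA^\bullet\lra R\rho_*\cO_{X^\an}.$$
Let $\cC$ be the cone of the first.

\begin{lem}\label{lem:Dolbeault}
The second map induces isomorphisms
$$R\Gamma(X;\cA^\bullet\otimes V)\cong R\Gamma(X^\an;V)\quad\text{and}\quad R\Hom_{\cD}(\cN,\cA^\bullet)\cong R\Hom_{\cD^\an}(\cN^\an,\cO_{X^\an})$$
for every algebraic vector bundle $V$ and every coherent $\cD_X$-module $\cN$.
\end{lem}
\begin{proof}
Cover $X$ by finitely many affine sets $X_{x_i}$, with the $x_i$ of the same degree. Augment the \v Cech complex of $\cA^q\otimes V$ by the space of smooth $V$-valued $(0,q)$-forms on $X^\an$. The result is the direct limit over $k$ of Koszul complexes on the $x_i^k$. Each of these is contractible, as there are smooth sections $y_i$ of a negative power of $L$ with $\sum y_ix_i^k=1$. This proves the first claim. The second follows by resolving $\cN$ by modules of the form $\cD_X\otimes V$.
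\end{proof}

It therefore suffices to show that $\cH^q(\cC)=0$ for $q\leq m-2$.

\begin{lem}\label{lem:Holonomic}
For $q\leq m-2$ the $\cD_X$-module $\cH^q(\cC)$ is holonomic, and hence has finite length.
\end{lem}
\begin{proof}
It is a quotient of $\cH^q(\cA^\bullet)$, so we consider that module. Let $U=X_x$ be affine and admit an \'etale map to $\mathbb A^n$, with $x$ of degree $d$. The module $\cH^q(\cA^\bullet)(U)$ is the increasing union of the subspaces
$$F_k=x^{-k}\cdot H^q_\hol(X;L^{dk}),$$
and $\dim F_k=O(k^n)$ by (\ref{eq:Growth}). Each regular function on $U$ sends $F_k$ into $F_{k+b}$, with $b$ independent of $k$. So does each vector field $\xi$ on $U$. Indeed $x^{b-1}\xi$ extends to $X$ for some $b$, and in a local frame
$$\xi(s/x^k)=(x\,\xi s-ks\,\xi x)/x^{k+1}.$$

The \'etale coordinates make the Weyl algebra a subalgebra of $\cD(U)$. By Bernstein's criterion \cite{Bernstein}, a module over the Weyl algebra with such a filtration has finite length. So our module is finitely generated over $\cD(U)$. The filtration shows that it has Gelfand--Kirillov dimension at most $n$, so it is holonomic.
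\end{proof}

\subsection{Rescaling irregular connections}

We recall what we need about an algebraic flat bundle $\cF$ on a smooth quasi-projective variety $Y$.
\begin{enumerate}[(a)]
\item Every projective compactification of $Y$ is dominated by a smooth one $\bar Y$, with normal crossing boundary $B$, on which $\cF(*B)$ is \emph{good} \cite{Kedlaya,Mochizuki}.
\item Good meromorphic flat bundles on $(\bar Y,B)$ are equivalent to good Stokes-filtered local systems $(\mathbb L,\mathbb L_{\leq\bullet})$ on the real oriented blow-up $\varpi$ of $B$. The filtration is indexed by the irregular values of the connection, and the analytic de Rham complex $\DR(\cF(*B))$ is isomorphic to $R\varpi_*\mathbb L_{\leq 0}$ \cite[Chapter 12]{Sabbah}.
\end{enumerate}
Multiplication by a real number $t>0$ preserves the ordering of irregular values in every direction. Reindexing the Stokes filtration thus gives a good meromorphic flat bundle whose irregular values are $t$ times the original ones; this is the deformation of \cite[\S 4.5]{Mochizuki}. As $\bar Y$ is projective, it is $\cF_t(*B)$ for an algebraic flat bundle $\cF_t$ on $Y$. By (b),
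\begin{equation}\label{eq:Rescale}
\DR(\cF_t(*B))\cong\DR(\cF(*B)),
\end{equation}
and $\cF_t$ is irreducible if $\cF$ is. If $\cF$ is irregular then the $\cF_t$ are pairwise non-isomorphic, because their irregular values along some component of $B$ differ.

\begin{proof}[Proof of Theorem \ref{thm:Comparison}]
Let $q$ be minimal such that $\cM=\cH^q(\cC)$ is non-zero, and suppose that $q\leq m-2$. By Lemma \ref{lem:Holonomic}, $\cM$ has a simple holonomic submodule. This is the minimal extension $j_{!*}\cF^\vee$ for an irreducible flat bundle $\cF$ on a smooth, affine, locally closed subvariety $j:Y\to X$. The module $j_!\cF^\vee$ has $j_{!*}\cF^\vee$ as its unique simple quotient. By the minimality of $q$,
\begin{equation}\label{eq:Ext}
\mathrm{Ext}^q_{\cD}(j_!\cF^\vee,\cC)=\Hom_{\cD}(j_!\cF^\vee,\cM)\neq 0.
\end{equation}

We compute the left-hand side topologically. Choose $\bar Y$ as in (a) so that $j$ extends to a map from $\bar Y$ to a projective compactification of $X$. Let $Y'\subset\bar Y$ be the preimage of $X$. Then $Y\subset Y'$, and $Y'\to X$ is proper.

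The holonomic dual of $j_!\cF^\vee$ is $j_+\cF$. So, up to a shift depending only on the dimensions, $R\Hom_\cD(j_!\cF^\vee,\cO_X)$ is the algebraic de Rham cohomology of $j_+\cF$. By GAGA on $\bar Y$ this is $R\Gamma(\bar Y^\an;\DR(\cF(*B)))$. By Lemma \ref{lem:Dolbeault}, $R\Hom_\cD(j_!\cF^\vee,\cA^\bullet)$ is, with the same shift, the analytic de Rham cohomology of $j_+\cF$ on $X^\an$. Analytification commutes with the proper direct image along $Y'\to X$, so this is $R\Gamma(Y'^{\an};\DR(\cF(*B)))$. Hence $R\Hom_\cD(j_!\cF^\vee,\cC)$ is a shift of the cone of the restriction map
\begin{equation}\label{eq:Restriction}
R\Gamma\big(\bar Y^\an;\DR(\cF(*B))\big)\lra R\Gamma\big(Y'^{\an};\DR(\cF(*B))\big).
\end{equation}

If $\cF$ is regular, then by Deligne's comparison theorem \cite{Deligne} both sides are the cohomology of $Y^\an$ with coefficients in the local system of $\cF$. The cone is then zero, contradicting (\ref{eq:Ext}). So $\cF$ is irregular.

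By (\ref{eq:Rescale}), the cone of (\ref{eq:Restriction}) is unchanged when $\cF$ is replaced by $\cF_t$. Thus (\ref{eq:Ext}) holds for every $\cF_t$, and every $j_{!*}\cF_t^\vee$ is a composition factor of $\cM$. These simple modules are pairwise non-isomorphic, which contradicts Lemma \ref{lem:Holonomic}.
\end{proof}

\section{Algebraising vector bundles}\label{sec:Bundles}

In this section $g\geq 4$, $h=g-1$ and $n=3g-3$, and $X$ is a finite cover of $\gM_g$ which is a variety. Let $\bar M$ be the coarse moduli space of stable curves, and $M^*$ be its image in the Satake compactification of $A_g$. Let $\bar X\to X^*$ be the normalisations of these in the function field of $X$. Both contain $X$ as an open set.

A point of $M^*$ records the positive genus components of the normalisation of a stable curve. The stratum where these have genera $g_1,\ldots,g_s$ has codimension
$$3\Big(g-\sum g_i\Big)+3(s-1)-\#\{i\mid g_i=1\}.$$
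As $g\geq 4$, the only boundary strata of codimension at most three are $(h,1)$, of codimension two, and $(h)$ and $(i,g-i)$ for $2\leq i\leq g/2$, of codimension three.

\subsection{Threefolds with contractible boundary}

Embed $M^*$ in a projective space by a power of the Hodge class $\lambda$. Let $T$ be its intersection with $n-3$ general hypersurfaces, of degrees $d_1,\ldots,d_{n-3}$. Write $Y\subset X$ and $\bar Y\subset\bar X$ for the preimages of $T$. By Bertini's theorem these are a smooth and a normal threefold.

\begin{prop}\label{prop:Contract}
For suitable degrees $d_i$ and general $T$, there is an effective Cartier divisor $D$ on $\bar Y$, with support $\bar Y\setminus Y$, such that $\cO(-D)|_D$ is ample.
\end{prop}

We need two lemmas. On the square of a curve $C$ of genus $h$, write $\Delta$ for the diagonal and $f$ for the sum of the two fibre classes. The first lemma, and its proof, are a special case of \cite{Kouvidakis}.

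\begin{lem}\label{lem:Square}
If $t>\max(2,h/2)$ is rational, then $(t+1)f-\Delta$ is ample for general $C$.
\end{lem}
\begin{proof}
Ampleness is Zariski open, so we may take $C$ to be a simply branched triple cover of $\bP^1$. Then $C\times_{\bP^1}C=\Delta+\Gamma$, where $\Gamma$ is irreducible of class $3f-\Delta$. Our class is $\Gamma+(t-2)f$, and its intersection number with $\Gamma$ is $4t-2h>0$. It is ample by Nakai's criterion.
\end{proof}

Let $M_h[3]$ be the moduli space of curves of genus $h$ with level 3 structure, $M_h[3]^*$ be its Satake compactification, and $\bP^1$ be the $j$-line. Taking products gives a finite map $M_h[3]^*\times\bP^1\to M^*$. It pulls $\lambda$ back to $\lambda_h+\lambda_1$, the sum of the Hodge classes of the two factors. Let $B$ be the preimage of $T$. As $h\geq 3$, the boundary of $M_h[3]^*$ has codimension two, so $B$ is a smooth complete curve in $M_h[3]\times\bP^1$. Its class is a multiple of $(\lambda_h+\lambda_1)^{3h-3}$, and so
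\begin{equation}\label{eq:Degrees}
\deg_B\lambda_h=(3h-3)\deg_B\lambda_1>0.
\end{equation}

\begin{lem}\label{lem:Semistable}
For suitable degrees $d_i$ and general $T$, the rank $h$ Hodge bundle $\mathbb E$ is semistable on $B$.
\end{lem}
\begin{proof}
We first show that $\mathbb E$ is slope semistable on $M_h[3]\times\bP^1$ with respect to $\lambda_h+\lambda_1$. Its maximal destabilising subsheaf is invariant under the deck group and under $\mathrm{PGL}_2$, so comes from a saturated subsheaf $F\subset\mathbb E$ on $\gM_h$. As $\Pic_\alg(\gM_h)$ is generated by $\lambda_h=\det\mathbb E$ \cite{AC}, we have $\det F=a\lambda_h$ for an integer $a$.

If $F\neq\mathbb E$ then $a/\operatorname{rk}F>1/h$, so $a\geq 1$. Then $\mathbb E/F$ has degree at most zero on a general complete intersection curve in $M_h[3]^*$. On such a curve $\mathbb E$ is the sum of an ample bundle and of a flat bundle, the latter coming from a proper sub-local system of the first cohomology of the fibres (Fujita's decomposition; see \cite{CD}). By the Lefschetz theorem the monodromy is Zariski dense in the symplectic group, so the flat summand is zero. Thus $\mathbb E$ is ample on the curve, and has no such quotient.

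Now we use Langer's restriction theorem \cite[Corollary 5.4]{Langer}. Let a torsion-free sheaf on a smooth projective variety be slope semistable for a nef and big divisor $H$. The theorem says that for all large $d$ it remains so on every smooth member of $|dH|$ on which its Jordan--H\"older factors are torsion-free. Apply this $n-3$ times, on a resolution of $M_h[3]^*\times\bP^1$, choosing $d_1,d_2,\ldots$ in turn. The result holds for general $T$ because semistability is an open condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Contract}]
Let $D$ be a multiple of the pullback of
$$\delta=\delta_0+b\,\delta_1+\sum_{i\geq 2}\delta_i,\qquad\text{where }b=\begin{cases}13/4&h=3,\\15/4&h\geq 4.\end{cases}$$
By the list of strata above, the part of the boundary of $\bar M$ lying over $T$ is covered by finitely many surfaces of the following three kinds. Each maps finitely to $\bar M$, so it suffices to show that $-\delta$ is ample on each. We use the standard formul\ae\ for the pullbacks of boundary classes under gluing maps \cite[Chapter XVII]{ACG}.

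\emph{Two components of genus at least two.} Over a point of the stratum $(i,g-i)$ lies a product $C_1\times C_2$. On it $-\delta=K_{C_1}+K_{C_2}$, which is ample.

\emph{A non-separating node.} Over a point of the stratum $(h)$ lies $C\times C$, where $C$ is a general curve of genus $h$. Here $-\delta_0=(2h-2)f+2\Delta$ and $\delta_1=\Delta$, so
$$-\delta=(2h-2)f-(b-2)\Delta.$$
This is a positive multiple of $(t+1)f-\Delta$, with $t=11/5$ if $h=3$ and $t=(8h-15)/7$ if $h\geq 4$. It is ample by Lemma \ref{lem:Square}.

\emph{An elliptic tail.} The remaining surface is the family $S\to B$ of curves of genus $h$. Let $\omega$ be its relative canonical class. Here $\delta_0=12\lambda_1$ and $-\delta_1=\omega+\lambda_1$, so
$$-\delta=b\Big(\omega-\frac{12-b}{b}\,\lambda_1\Big).$$

Let $\Gamma$ be the normalisation of a curve in $S$ which dominates $B$. As $\omega|_\Gamma$ is a quotient of $\mathbb E|_\Gamma$, Lemma \ref{lem:Semistable} gives $\deg_\Gamma\omega\geq\frac1h\deg_\Gamma\lambda_h$. For $h=3$ we use a different bound. After base change to $\Gamma$ we have a section $\sigma$, and the Hodge index theorem gives $(\omega-4\sigma)^2\leq 0$. Since $\omega^2=12\deg_\Gamma\lambda_h$ and $\sigma^2=-\deg_\Gamma\omega$, this says that $\deg_\Gamma\omega\geq\frac12\deg_\Gamma\lambda_h$.

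By (\ref{eq:Degrees}), the class $\omega-\kappa\lambda_1$ is therefore nef on $S$, with $\kappa=3$ if $h=3$ and $\kappa=9/4$ if $h\geq 4$. As $\omega$ is relatively ample and $\deg_B\lambda_1>0$, the class $\omega-\kappa'\lambda_1$ is ample for all $\kappa'<\kappa$. Finally, $(12-b)/b$ is $35/13<3$ in the first case and $11/5<9/4$ in the second.
\end{proof}

\begin{cor}\label{cor:Threefold}
For $T$ as in Proposition \ref{prop:Contract}, every holomorphic vector bundle on $Y$ is algebraic.
\end{cor}
\begin{proof}
By Grauert's criterion \cite{Grauert}, there is a map from $\bar Y$ to a normal complex space which contracts $D$ to a finite set and is an isomorphism on $Y$. A reflexive coherent sheaf on a normal complex space extends coherently across any analytic subset of codimension at least three \cite{FG,Siu69}. Pulling back such an extension gives a coherent sheaf on the projective variety $\bar Y$, which is algebraic by GAGA.
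\end{proof}

\subsection{From slices to the whole space}

We use the following case of Siu's Hartogs theorem for sheaves \cite{Siu71}. Let $\Omega\subset\bC^{n-2}$ and $P\subset\bC^2$ be polydiscs, with $P$ centred at $0$, and let $\cF$ be a holomorphic vector bundle on $\Omega\times(P\setminus 0)$. Suppose that the restriction of $\cF$ to $\{t\}\times(P\setminus 0)$ extends coherently to $\{t\}\times P$, for all $t$ in a non-empty open set. Then $\cF$ extends coherently to $\Omega\times P$. In that case its direct image on $\Omega\times P$ is coherent \cite{Serre}.

\begin{prop}\label{prop:Algebraic}
Every holomorphic vector bundle $\cE$ on $X$ is algebraic.
\end{prop}
\begin{proof}
Let $\iota:X\to X^*$ be the inclusion and $Z=X^*\setminus X$, which has dimension $n-2$. By GAGA on $X^*$ it suffices to show that $\iota_*\cE$ is coherent near each $z\in Z$.

Take a linear form $x$ with $x(z)\neq 0$, and general forms $G_1,\ldots,G_{n-2}$ of degrees $d_1,\ldots,d_{n-3}$ and $d_{n-2}=1$. Let $\tau=(G_i/x^{d_i})_i$, a map to $\bC^{n-2}$ defined near $z$. The fibre of $\tau$ through $z$ is a surface, which meets $Z$ in a finite set. So there are holomorphic functions $f_1,f_2$ near $z$ which vanish on $Z$ and have $z$ as an isolated common zero on this surface. For a suitable neighbourhood $U$ of $z$ we obtain a finite map
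$$p=(\tau,f_1,f_2):U\lra\Omega\times P$$
with $p(U\cap Z)\subset\Omega\times 0$. Over $\Omega\times(P\setminus 0)$ it is a finite map of manifolds, hence flat, so $\cF=p_*\cE$ is a vector bundle there.

For general $t\in\Omega$, the equations $G_i=t_ix^{d_i}$ with $i\leq n-3$ define a threefold to which Corollary \ref{cor:Threefold} applies. The restriction of $\cE$ to this threefold is algebraic, so extends coherently to its closure in $X^*$. Restricting to $\tau^{-1}(t)$ and applying $p_*$ gives a coherent extension of $\cF|_{\{t\}\times(P\setminus 0)}$. By Siu's theorem, the direct image of $\cF$ on $\Omega\times P$ is coherent.

The set $p^{-1}(\Omega\times 0)$ has codimension two, so by Hartogs' theorem on $X$ this direct image is $p_*(\iota_*\cE)$. As $p$ is finite, $\iota_*\cE$ is coherent on $U$.
\end{proof}

\section{Passing to orbifolds and gerbes}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
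First let $\gX=X$ be a finite cover which is a variety. The function of Theorem \ref{thm:Concave} pulls back to $X$, so $X$ is concave of order $g-1$. Part (ii) follows from Theorem \ref{thm:Comparison} and the finiteness theorem of Andreotti and Grauert. Its case $q=0$ says that analytification is fully faithful, and then Proposition \ref{prop:Algebraic} gives part (i).

A general finite cover has the form $X\hcoker G$, with $X$ as above and $G$ finite. Its cohomology groups are the $G$-invariants in those of $X$, which gives (ii). A holomorphic $G$-equivariant structure on an algebraic bundle is algebraic by full faithfulness, which gives (i).

Finally let $\gX$ be a component of $\gM_g^{1/r}$, which is a $\bZ/r$-gerbe over a finite cover $\widetilde\gX$. A vector bundle on $\gX$ is the sum of its weight spaces for the central subgroup $\bZ/r$. The part of weight zero descends to $\widetilde\gX$, and the other parts have no cohomology. This gives (ii).

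There are non-zero algebraic bundles of every weight. For example, twist a power of the universal $r$-th root by a high power of the relative canonical bundle, and take the direct image. If $\cE$ is holomorphic of weight $w$, choose such a bundle $W$ of weight $-w$. Then $\cE\otimes W$ descends to $\widetilde\gX$, so is algebraic. Now $\cE$ is the image of a holomorphic idempotent endomorphism of $\cE\otimes W\otimes W^\vee$. This endomorphism is algebraic by (ii), and hence so is $\cE$.
\end{proof}

\appendix

\section{A growth estimate}\label{app}

It remains to prove (\ref{eq:Growth}).

\begin{prop}
Let $X$ be a complex manifold of dimension $n$ which is concave of order $m$, and $L$ be a holomorphic line bundle. Then $\dim H^q(X;L^k)=O(k^n)$ for $0\leq q\leq m-2$.
\end{prop}
\begin{proof}
Let $\Omega=\{\psi>c\}$ with $c$ close to $c_0$. We use two facts from \cite{AG}; see also \cite{HL}. The first is that $H^q(X;L^k)\to H^q(\Omega;L^k)$ is an isomorphism of finite-dimensional spaces. The second is the bumping lemma. It provides open sets $\Omega=\Omega_0\subset\cdots\subset\Omega_N$ with $\bar\Omega\subset\Omega_N$, and open sets $U_i\Supset\Omega_{i+1}\setminus\Omega_i$ so small that $L$ is trivial on them, such that
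\begin{equation}\label{eq:Bump}
H^q(\Omega_{i+1}\cap U_i;\cO)\lra H^q(\Omega_i\cap U_i;\cO)
\end{equation}
is surjective.

Choose finitely many triples of coordinate balls $B'_a\Subset B_a\Subset B_a''\Subset\Omega_N$, such that the $B'_a$ cover $\bar\Omega$ and $L$ is trivial on each $B''_a$. Fix metrics on $X$ and $L$. Let $\cZ_k$ be the Hilbert space of square-integrable holomorphic \v Cech $q$-cocycles for $L^k$ on the cover $(B_a)$, with norm $\|z\|$. Let $|z|$ be the supremum norm of the restriction of $z$ to the cover $(B'_a)$. The natural map $r:\cZ_k\to H^q(\Omega;L^k)$ is surjective, because every class extends to $X$. Its kernel is closed, because finite-dimensional cohomology is Hausdorff.

We claim that there is a constant $C$ such that for all $k\geq 1$ and $z\in\cZ_k$ there is a $z'\in\cZ_k$ with
\begin{equation}\label{eq:Improve}
r(z')=r(z)\qquad\text{and}\qquad\|z'\|\leq C^k|z|.
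\end{equation}
It is constructed in three steps.
\begin{enumerate}[(1)]
\item A partition of unity subordinate to $(B'_a)$ converts $z$ to a $\bar\partial$-closed form $\beta$ on $\Omega_0$. By Cauchy's estimates, each $C^s$-norm of $\beta$ is at most $C_s^k|z|$.
\item Given a closed form $\beta$ on $\Omega_i$, use (\ref{eq:Bump}) to write $\beta=\tilde\beta+\bar\partial\gamma$ on $\Omega_i\cap U_i$, with $\tilde\beta$ closed on $\Omega_{i+1}\cap U_i$. Let $\theta$ have compact support in $U_i$ and be $1$ near the closure of $\Omega_{i+1}\setminus\Omega_i$. Then $\beta-\bar\partial(\theta\gamma)$ extends by $\tilde\beta$ to a closed form on $\Omega_{i+1}$. Repeat this until $\Omega_N$ is reached.
\item Convert the resulting form to a \v Cech cocycle on $(B''_a)$, by solving $\bar\partial$ on the intersections of these balls, which are Stein. Let $z'$ be its restriction to $(B_a)$.
\end{enumerate}
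Steps (2) and (3) consist of a fixed finite number of choices of preimages under continuous surjections of Fr\'echet spaces. In trivialisations of $L$, these surjections do not depend on $k$. By the open mapping theorem, any prescribed seminorm of the preimage can be controlled by some seminorm of the given element. We prescribe these seminorms working backwards from the last step. Changing the trivialisation of $L^k$ changes a $C^s$-norm on a compact set by at most a factor exponential in $k$. This proves (\ref{eq:Improve}).

Now cover the closure of each $(q+1)$-fold intersection of the $B'_a$ by finitely many small balls, whose concentric triples lie in the corresponding intersection of the $B_a$. Let $\cZ_k^j\subset\cZ_k$ consist of the cocycles whose components vanish to order $j$ at the centres of these balls. It has codimension $O(j^n)$, uniformly in $k$. By the Schwarz lemma we have $|z|\leq C^k2^{-j}\|z\|$ on $\cZ_k^j$, after increasing $C$.

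Take $j=Ak$, for an integer $A$ with $2^A>C^2$. By (\ref{eq:Improve}), every non-zero $z\in\cZ_k^j$ has the same image under $r$ as a cocycle of strictly smaller norm, so is not orthogonal to $\ker r$. Hence $(\ker r)^\perp\cong H^q(X;L^k)$ has dimension at most the codimension of $\cZ_k^{Ak}$, which is $O(k^n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A.~Andreotti and H.~Grauert. Th\'eor\`emes de finitude pour la cohomologie des espaces complexes. {\em Bull. Soc. Math. France}, 90:193--259, 1962.

\bibitem{AC} E.~Arbarello and M.~Cornalba. The Picard groups of the moduli spaces of curves. {\em Topology}, 26:153--171, 1987.

\bibitem{ACG} E.~Arbarello, M.~Cornalba, and P.~A. Griffiths. {\em Geometry of algebraic curves, Volume II}. Springer, 2011.

\bibitem{Bernstein} I.~N. Bernstein. The analytic continuation of generalized functions with respect to a parameter. {\em Funct. Anal. Appl.}, 6:273--285, 1972.

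\bibitem{CD} F.~Catanese and M.~Dettweiler. Answer to a question by Fujita on variation of Hodge structures. {\em Adv. Stud. Pure Math.}, 74:73--102, 2017.

\bibitem{Deligne} P.~Deligne. {\em \'Equations diff\'erentielles \`a points singuliers r\'eguliers}. Lecture Notes in Mathematics 163. Springer, 1970.

\bibitem{Demailly} J.-P. Demailly. {\em Complex analytic and differential geometry}. Online book, 2012.

\bibitem{ERW} J.~Ebert and O.~Randal-Williams. Stable cohomology of the universal Picard varieties and the extended mapping class group. {\em Doc. Math.}, 17:417--450, 2012.

\bibitem{FPT} F.~F. Favale, G.~P. Pirola, and S.~Torelli. Holomorphic 1-forms on the moduli space of curves. {\em Geom. Topol.}, 28:3001--3022, 2024.

\bibitem{FG} J.~Frisch and J.~Guenot. Prolongement de faisceaux analytiques coh\'erents. {\em Invent. Math.}, 7:321--343, 1969.

\bibitem{Grauert} H.~Grauert. \"Uber Modifikationen und exzeptionelle analytische Mengen. {\em Math. Ann.}, 146:331--368, 1962.

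\bibitem{Grayson} D.~R. Grayson. Reduction theory using semistability. {\em Comment. Math. Helv.}, 59:600--634, 1984.

\bibitem{Hartshorne} R.~Hartshorne. {\em Ample subvarieties of algebraic varieties}. Lecture Notes in Mathematics 156. Springer, 1970.

\bibitem{HL} G.~M. Henkin and J.~Leiterer. {\em Andreotti--Grauert theory by integral formulas}. Birkh\"auser, 1988.

\bibitem{HTT} R.~Hotta, K.~Takeuchi, and T.~Tanisaki. {\em $D$-modules, perverse sheaves, and representation theory}. Birkh\"auser, 2008.

\bibitem{Kedlaya} K.~S. Kedlaya. Good formal structures for flat meromorphic connections, II: excellent schemes. {\em J. Amer. Math. Soc.}, 24:183--229, 2011.

\bibitem{Kouvidakis} A.~Kouvidakis. Divisors on symmetric products of curves. {\em Trans. Amer. Math. Soc.}, 337:117--128, 1993.

\bibitem{Lan} K.-W. Lan. Higher Koecher's principle. {\em Math. Res. Lett.}, 23:163--199, 2016.

\bibitem{Langer} A.~Langer. Semistable sheaves in positive characteristic. {\em Ann. of Math. (2)}, 159:251--276, 2004.

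\bibitem{Marinescu} G.~Marinescu. The Laplace operator on high tensor powers of line bundles. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 23, 1996.

\bibitem{Mochizuki} T.~Mochizuki. {\em Wild harmonic bundles and wild pure twistor $D$-modules}. Ast\'erisque 340, 2011.

\bibitem{Mondello} G.~Mondello. On the cohomological dimension of the moduli space of Riemann surfaces. {\em Duke Math. J.}, 166:1463--1515, 2017.

\bibitem{Ogus} A.~Ogus. Local cohomological dimension of algebraic varieties. {\em Ann. of Math. (2)}, 98:327--365, 1973.

\bibitem{RW} O.~Randal-Williams. The Picard group of the moduli space of $r$-Spin Riemann surfaces. arXiv:1102.0715, 2011.

\bibitem{Sabbah} C.~Sabbah. {\em Introduction to Stokes structures}. Lecture Notes in Mathematics 2060. Springer, 2013.

\bibitem{Serre} J.-P. Serre. Prolongement de faisceaux analytiques coh\'erents. {\em Ann. Inst. Fourier}, 16:363--374, 1966.

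\bibitem{Siu69} Y.-T. Siu. Extending coherent analytic sheaves. {\em Ann. of Math. (2)}, 90:108--143, 1969.

\bibitem{Siu71} Y.-T. Siu. A Hartogs type extension theorem for coherent analytic sheaves. {\em Ann. of Math. (2)}, 93:166--188, 1971.

\bibitem{Siu76} Y.-T. Siu. Every Stein subvariety admits a Stein neighborhood. {\em Invent. Math.}, 38:89--100, 1976.

\end{thebibliography}

\end{document}
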